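\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The sign of the height]{The sign of the height on determinant motives of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

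\begin{abstract}
We study the sign of the Beilinson--Bloch height of codimension two cycles on abelian varieties over number fields. Let $A$ be an abelian variety, not of Weil type, whose first cohomology has rank two over a CM field $E$, and let $B$ be any abelian variety. We show that the height is non-negative on the motive $\det_E h^1(A)\otimes h^1(B)$, as predicted by the arithmetic Hodge index conjecture. This motive has Hodge level three, and neither $A$ nor $B$ needs to be of CM type. As an application we obtain the non-negativity of the height of the Ceresa cycle for every member of a non-hyperelliptic family of curves of genus four. The case of an arbitrary curve is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
Let $\mathcal X\to S$ be a stable curve of genus $g\ge2$ with smooth generic fiber, where $S$ is a projective curve or the spectrum of a ring of integers. The work of S.~Zhang \cite{zhgs} gives the relation
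\begin{equation}\label{fundamental}
h(\mathcal X/S)=\frac{3g-3}{2g+1}\,c(\mathcal X/S)+\lambda(\mathcal X/S)
\end{equation}
between the modular or Faltings height, the height of the Ceresa cycle, and a sum of local invariants. R.~de Jong and F.~Shokrieh \cite{djs} show that these local invariants govern the jumps of the archimedean height of the Ceresa cycle. When $S$ is a complex curve they also write $c(\mathcal X/S)$ as the integral of a semi-positive current, which makes its sign evident.

Over a number field no such formula is available. The inequality $c(\mathcal X/S)\ge0$ is then part of \cite[Conjecture~1.4.1]{zhgs}. It is an instance of the Hodge index conjecture of Beilinson \cite{be} and Gillet--Soul\'e \cite{gs}, which predicts in particular that a primitive, homologically trivial cycle of codimension two has non-negative height.

\subsection{Earlier work}
For divisors the arithmetic Hodge index theorem is due to Faltings \cite{fa}, Hriljac \cite{hr} and Moriwaki \cite{mo}. On abelian varieties the height pairing exists in every codimension by K\"unnemann \cite{ku}. Extending a formula of Zhang, K.~Gu \cite{gu} expresses it through the Poincar\'e bundle. For cycles algebraically equivalent to zero it reduces to the N\'eron--Tate pairing.

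For the Ceresa cycle, Z.~Gao and Zhang \cite{gz} prove a lower bound, with an additive constant, on a dense open subset of the moduli space. K.~Dong \cite{do} proves that the underlying adelic line bundle is geometrically nef. Intersections of nef classes on powers of a curve were used by de Jong \cite{dj} and R.~Wilms \cite{wi} to bound the self-intersection of the admissible dualizing sheaf from below. Wilms obtains one half of the bound that is equivalent to $c(\mathcal X/S)\ge0$.

\subsection{Main result}
All varieties in this paper are defined over $\overline\qq\subset\cc$, and all heights are normalized to be independent of the field of definition.

Let $E$ be a CM field and let $A$ be an abelian variety with $E\subset\End(A)_\qq$ and $\dim_EH^1(A,\qq)=2$. For an embedding $\sigma\colon E\to\cc$ let $V_\sigma\subset H^1(A,\cc)$ be the corresponding eigenspace. We say that $A$ is \emph{of Weil type} if every line $\bigwedge^2V_\sigma$ has type $(1,1)$. In that case these lines are spanned by divisor classes, and we are in the classical N\'eron--Tate situation.

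Let $B$ be a non-zero abelian variety. Choose symmetric ample classes $\theta_A$ and $\theta_B$ such that the Rosati involution of $\theta_A$ induces complex conjugation on $E$. Put $\Theta=\theta_A+\theta_B$ on $A\times B$, and $N=\dim(A\times B)$. The group
\[
U=\{u\in E:u\bar u=1\}\times\{\pm1\}
\]
acts on $A\times B$ by quasi-isogenies preserving $\Theta$. We say that $z\in\CH^2(A\times B)_\qq$ \emph{belongs to} $\det_Eh^1(A)\otimes h^1(B)$ if $[m]^*z=m^3z$ for all $m$, and if with complex coefficients we can write
\[
z=\sum_\sigma z_\sigma,\qquad (u,\epsilon)^*z_\sigma=\sigma(u)^2\epsilon\,z_\sigma\quad\text{for all }(u,\epsilon)\in U.
\]
Such a class is homologically trivial. It is called \emph{primitive} if $\Theta^{N-2}z=0$.

\begin{mainthm}\label{thm:A}
Assume that $A$ is not of Weil type. Every primitive class $z$ that belongs to $\det_Eh^1(A)\otimes h^1(B)$ satisfies
\[
\pair{z,\Theta^{N-3}z}_{\mathrm{BB}}\ge0 .
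\]
\end{mainthm}

The motive in Theorem~\ref{thm:A} has a non-zero part of type $(3,0)$, so it is not a Tate twist of the $h^1$ of an abelian variety. If some $\bigwedge^2V_\sigma$ has type $(1,1)$, then $A$ moves in a family of positive dimension whose general member is not of CM type. There is no condition on $B$.

\subsection{Application to the Ceresa cycle}

\begin{mainthm}\label{thm:B}
Let $t\in\overline\qq\setminus\{0,1\}$ and let $X$ be the smooth projective curve of genus four given by $y^5=x(x-1)(x-t)$. The height of the Ceresa cycle of $X$ is non-negative. Equivalently, a stable model of $X$ satisfies $h(\mathcal X/S)\ge\lambda(\mathcal X/S)$. The same holds for every curve of genus at least two whose Jacobian is of CM type.
\end{mainthm}

\subsection{A cubic inequality}\label{sec:cubic}
Both theorems follow from an inequality between arithmetic intersection numbers. Let $(A,\theta_A)$ now be any polarized abelian variety, with Rosati involution $\dagger$. A \emph{unitary datum} on $A$ is a non-zero homomorphism of $\rr$-algebras $\iota\colon\cc\to\End(A)_\rr$, not necessarily unital, with $\iota(\bar\lambda)=\iota(\lambda)^\dagger$. Its \emph{rank} is the dimension of the space $V\subset H^1(A,\cc)$ on which every $\iota(\lambda)$ acts as $\lambda$.

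For an abelian variety $J$, the space $\iota(1)\Hom(J,A)_\rr$ is a complex vector space, and $\theta(u)=u^*\theta_A$ satisfies $\theta(\lambda u)=|\lambda|^2\theta(u)$ on it. Hence there is a unique hermitian form $\pair{u,v}$ with values in $\NS(J)_\cc$, linear in $u$, such that $\pair{u,u}=\theta(u)$. For a unitary datum on a second polarized abelian variety $B$ we write $\eta(u)$ and $[u,v]$ for the same objects. All classes carry their canonical adelic metrics.

\begin{mainthm}\label{thm:C}
Let $A$ carry a unitary datum of rank two such that $\bigwedge^2V$ pairs to zero with every curve in $A$. Let $B$ carry a unitary datum of any rank. Write $(x,y)$ and $(x',y')$ for the projections of $(A\times B)^2$ onto its two factors, composed with the idempotents $\iota(1)$. Then every real one-cycle $Z$ on $A\times B$ satisfies
\[
-\pair{x,x'}^2\,[y',y]\cdot(Z\times Z)\ \ge\ 0 .
\]
\end{mainthm}

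\subsection{The method and its limits}
Suppose that the left hand side is negative. We may take $Z$ to be effective, and we consider the canonical height of its projection to $A$, suitably normalized. We cut $Z\times Z$ by a small section of
\[
\theta(x+ix')+\varepsilon\,\eta(y-y')
\]
and map the resulting curve to $A$ by $x+x'$. For $\varepsilon=0$ the normalized height does not go up. To first order in $\varepsilon$ it goes down, because of the assumed sign. The second order error involves one further height, which we control by a similar construction on $Z\times Z\times Z$. It follows that the normalized height can always be lowered by a definite amount, which is absurd.

Perturbing a class of height zero is the variational idea of Szpiro, Ullmo and Zhang \cite{suz}, developed further by Yuan \cite{yu}. Our calculus on powers of a curve is close to that of \cite{dj,wi}.

The argument uses both the rank two hypothesis and the scalar $i$. It does not prove Zhang's inequality for an arbitrary curve, and it says nothing new about a product of three elliptic curves without complex multiplication. We also do not determine when the height vanishes.

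\subsection{Overview of the paper}
In \S\ref{sec:int} we collect facts on canonical intersection numbers. In \S\ref{sec:conf} we introduce balanced configurations and the rules for computing with them. The constructions on the triple and on the double product are in \S\ref{sec:triple} and \S\ref{sec:double}. We prove Theorem~\ref{thm:C} in \S\ref{sec:proofC}, and deduce Theorems~\ref{thm:A} and~\ref{thm:B} in \S\ref{sec:appl}.

\section{Canonical intersection numbers}\label{sec:int}

\subsection{Conventions}
Let $J$ be an abelian variety. We represent the elements of $\NS(J)_\qq$ by symmetric $\qq$-line bundles with their canonical adelic metrics \cite{zhsm}. This is additive and compatible with homomorphisms. For a real cycle $W$ of dimension $r$ and classes $N_j\in\NS(J)_\cc$ we write $N_0\cdots N_r\cdot W$ for the arithmetic intersection number, and $\deg(N_1\cdots N_r\cdot W)$ for the geometric one. Both are multilinear and satisfy the projection formula. Both are non-negative when $W$ is effective and the $N_j$ are real and nef.

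The pullback $N(u)=u^*N$ is quadratic in the homomorphism $u$, so it is defined for homomorphisms with real coefficients. It preserves nefness by continuity. We put $N(u,v)=N(u+v)-N(u)-N(v)$.

Let $Y\subset J$ be integral of dimension $r\ge1$, and let $s$ be a non-zero rational section on $Y$ of a symmetric line bundle $L$. Then \cite{ct}
\begin{equation}\label{induction}
N_1\cdots N_r\cdot\divisor(s)=L\,N_1\cdots N_r\cdot Y+\sum_v\int\log\|s\|_v\,d\mu_v .
\end{equation}
Here the sum runs over the places of a field of definition, with the usual weights, and $\mu_v=c_1(N_1)\cdots c_1(N_r)$ is a measure on the analytification of $Y$ at $v$. It has total mass $\deg(N_1\cdots N_r\cdot Y)$, and it is positive if the $N_j$ are nef.

\begin{lem}\label{lem:small}
Let $L\in\NS(J)_\qq$ be ample, and let
\[
\kappa<\frac{L^{r+1}\cdot Y}{(r+1)\deg(L^r\cdot Y)} .
\]
There are $m>0$ and a non-zero section $s$ of $mL$ on $Y$ such that the effective cycle $Y'=\frac1m\divisor(s)$ satisfies, for all nef classes $N_j$,
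\[
N_1\cdots N_r\cdot Y'\le L\,N_1\cdots N_r\cdot Y-\kappa\deg(N_1\cdots N_r\cdot Y).
\]
\end{lem}

\begin{proof}
The arithmetic Hilbert--Samuel formula and Minkowski's theorem give $s$ with $\sum_v\log\|s\|_{v,\sup}\le-m\kappa$, see \cite[\S1]{zhsm}. Now apply \eqref{induction}.
\end{proof}

\begin{lem}\label{lem:null}
Let $M\in\NS(J)_\rr$ be nef with $M^2=0$ in cohomology. Then every arithmetic intersection number $M^2N_2\cdots N_r\cdot W$ vanishes.
\end{lem}

\begin{proof}
We may take $W$ integral and the $N_j$ ample. We use descending induction on $r$. For $W=J$ the claim follows by pulling back along $[2]$. Otherwise choose an integral $Y\supset W$ of dimension $r+1$, and a non-zero section $s$ of an ample bundle on $Y$ that vanishes on $W$. The measures in \eqref{induction} are positive of mass zero. Hence $M^2N_2\cdots N_r\cdot\divisor(s)=0$ by induction. Every component of $\divisor(s)$ contributes a non-negative number, so the contribution of $W$ is zero.
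\end{proof}

\subsection{Products}
Let $J'$ be a second abelian variety. The space $\NS(J\times J')_\cc$ is the direct sum of $\NS(J)_\cc$, the bilinear classes, and $\NS(J')_\cc$. We say that these have \emph{degree} two, one and zero in $J$. The degree of a product of homogeneous classes is the sum of their degrees.

\begin{lem}\label{lem:contract}
Let $Z$ be a one-cycle on $J$ and $W$ a cycle on $J'$. Consider an arithmetic intersection number $N_1\cdots N_k\cdot(Z\times W)$ of homogeneous classes.
\begin{itemize}
\item[(a)] It vanishes if its degree in $J$ is less than two.
\item[(b)] If $N_1$ has degree two and the other classes have degree zero, it equals $\deg(N_1\cdot Z)\,(N_2\cdots N_k\cdot W)$.
\item[(c)] If $N_1,N_2$ have degree one and the other classes have degree zero, it equals $KN_3\cdots N_k\cdot W$. Here $K\in\NS(J')_\cc$ is obtained by integrating $N_1N_2$ over $Z$ in cohomology.
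\end{itemize}
\end{lem}

\begin{proof}
We may assume that the classes are rational and that $Z$ is integral, with normalization $C$. In all cases we may assume that $N_3,\dots,N_k$ come from $J'$. The number then equals $KN_3\cdots N_k\cdot W$, where $K$ is the adelic Deligne pairing of $N_1$ and $N_2$ along $C\times J'\to J'$, see \cite[Chapter~4]{yz}. If $N_2$ comes from $J'$, then $K$ is $N_2$ multiplied by the degree of $N_1$ on the fibers. This gives (a) and (b). In case (c) we have $(\mathrm{id}\times[2])^*N_j=2N_j$ for $j=1,2$, hence $[2]^*K=4K$. Thus $K$ is symmetric and its metric is the canonical one \cite[\S2]{zhsm}. Its cohomology class is as stated.
\end{proof}

The next lemma says that for certain cubic expressions the integrals in \eqref{induction} disappear. A similar scaling argument is used in \cite[\S3]{gu}.

\begin{lem}\label{lem:cubic}
Let $Y\subset J$ and $W\subset J'$ be integral, of dimensions $r\ge2$ and $p\ge1$. Let $\Pi$ be a product of three bilinear classes, $r-2$ classes from $J$, and $p-1$ classes from $J'$. For every non-zero rational section $s$ on $Y$ of a symmetric line bundle $L$ we have
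\[
\Pi\cdot(\divisor(s)\times W)=L\,\Pi\cdot(Y\times W).
\]
\end{lem}

\begin{proof}
Write $\Pi=K_1K_2K_3\Pi'$ with the $K_j$ bilinear. We may assume that the $K_j$ are real and that the factors of $\Pi'$ are nef. Choose ample classes $H$ on $J$ and $H'$ on $J'$ such that all $H+H'\pm K_j$ are nef. Put $H_t=tH+t^{-1}H'$ for $t>0$. Pulling back along $(t^{1/2},t^{-1/2})$ shows that $H_t\pm K_j$ is nef. Since $2K_j=(H_t+K_j)-(H_t-K_j)$, the total variation of the measure attached to $\Pi$ at any place is at most
\[
\deg(H_t^3\,\Pi'\cdot(Y\times W))=3t\deg(H^2H'\,\Pi'\cdot(Y\times W)).
\]
Letting $t\to0$ we see that this measure is zero. Now apply \eqref{induction}.
\end{proof}

\section{Balanced configurations}\label{sec:conf}

Until the end of \S\ref{sec:proofC} we fix unitary data on $A$ and $B$ as in Theorem~\ref{thm:C}. We let $n$ be the rank of the datum on $B$, and we write $1_A$ and $1_B$ for the two idempotents $\iota(1)$. We put $\zeta=\exp(\pi i/4)$.

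\subsection{Configurations}
A \emph{configuration} consists of an abelian variety $J$, an effective real one-cycle $Z$ on $J$, and elements $x\in1_A\Hom(J,A)_\rr$ and $y\in1_B\Hom(J,B)_\rr$. We usually denote it by $Z$. The sum of two configurations is the cycle $Z\times0+0\times Z'$ on $J\times J'$, with the maps $x+x'$ and $y+y'$. We define
\[
\begin{gathered}
b(Z)=\theta(x)^2\cdot Z,\qquad c(Z)=\theta(x)\,\eta(y)\cdot Z,\\
h(Z,Z')=-\pair{x,x'}^2[y',y]\cdot(Z\times Z').
\end{gathered}
\]
The numbers $b$ and $c$ are additive and non-negative. The pairing $h$ is additive in each variable and hermitian, so that $h(Z)=h(Z,Z)$ is real.

Replacing $(x,y)$ by $(\zeta x,\zeta^2y)$ does not change $b(Z)$, $c(Z)$ or $h(Z,\cdot)$. The \emph{average} of $Z$ is one eighth of the sum of the eight configurations obtained by repeating this substitution.

\subsection{The degree operator}
Write $w=(x,y)$ and $\Theta=\theta_A+\theta_B$. If $Z$ is an integral curve with normalization $C$, then $w$ induces $\tilde w\in\Hom(\Jac C,A\times B)_\rr$, and we put
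\[
D(Z)=\tilde w\,\tilde w^\dagger\in\End(A\times B)_\rr .
\]
We extend this linearly in $Z$, and call $D(Z)$ the \emph{degree operator}. Up to sign it is the classical endomorphism attached to a curve and a polarization \cite[\S\S5.4 and~11.6]{bl}. It is symmetric and positive semidefinite. Under the polarization it corresponds to the alternating form $(\alpha,\alpha')\mapsto\int_Zw^*\alpha\wedge w^*\alpha'$ on $H^1(A\times B,\rr)$. For $u,v\in\Hom(J',A\times B)_\rr$ we have, in cohomology,
\begin{equation}\label{matsusaka}
\int_Z\Theta(w)=\tfrac12\Tr\bigl(D(Z)\mid H^1\bigr),\qquad
\int_Z\Theta(w,u)\,\Theta(w,v)=-\Theta(D(Z)u,v).
\end{equation}
We write $D_A(Z)$ and $D_B(Z)$ for the two diagonal blocks.

The class $x_*[Z]$ is a real combination of classes of curves in $A$. The hypothesis of Theorem~\ref{thm:C} therefore says that the above alternating form vanishes on $V\times V$. Equivalently,
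\begin{equation}\label{commutes}
D_A(Z)\text{ commutes with }\iota(\cc)\text{ for every configuration }Z.
\end{equation}

\begin{definition}
A configuration $Z$ is \emph{balanced}, with parameters $d,e>0$, if it is the average of a configuration and $D(Z)=d\,1_A\oplus e\,1_B$. If moreover $h(Z)<0$ we call $Z$ \emph{negative}, and we put
\[
\beta(Z)=\frac{e\,b(Z)}{|h(Z)|},\qquad\gamma(Z)=\frac{d\,c(Z)}{|h(Z)|}.
\]
\end{definition}

The numbers $\beta$ and $\gamma$ do not change when we multiply $Z$, $x$ and $y$ by positive constants. By doing so we can \emph{normalize} a negative configuration, so that $d=e=1$ and $h=-1$. Then $b=\beta$ and $c=\gamma$.

\begin{lem}\label{lem:balance}
\begin{itemize}
\item[(a)] For every configuration $Z$ there is a balanced configuration $Z'$ with $h(Z')=h(Z)$ and $c(Z')=c(Z)$.
\item[(b)] Suppose that $D(Z_j)\to d\,1_A\oplus e\,1_B$ with $d,e>0$. Then the $Z_j'$ can be chosen so that their parameters tend to $(d,e)$ and $b(Z_j')-b(Z_j)\to0$.
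\end{itemize}
\end{lem}

\begin{proof}
Replace $Z$ by its average. Then $D(Z)$ is block diagonal, and both blocks commute with $\iota(\cc)$. Let $d'$ be larger than the eigenvalues of $D_A(Z)$, and put $R=(d'1_A-D_A(Z))^{1/2}$. Fix an effective one-cycle $C_A$ on $A$ whose class is proportional to $\theta_A^{\dim A-1}$. With the right scaling of $C_A$, which is independent of $R$, the configuration $(A,C_A,R,0)$ has degree operator $R^2\oplus0$. We add its average to $Z$, and we do the same on $B$. The result is balanced. The added configurations have $x=0$ or $y=0$, so they do not affect $c$ or $h$. In the situation of (b) we can let $R\to0$, and then their contribution to $b$ tends to zero.
\end{proof}

\subsection{Rules of calculation}\label{sec:rules}
Let $Z$ be balanced. On a power $J^m$ we write $(x_j,y_j)$ for the maps on the $j$-th factor, and we put
\[
\theta_j=\theta(x_j),\qquad\eta_j=\eta(y_j),\qquad p_{jk}=\pair{x_j,x_k}.
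\]
By Lemma~\ref{lem:contract} and \eqref{matsusaka}, a factor $Z$ on which a monomial has degree two can be removed by means of the substitutions
\begin{equation}\label{rules}
\begin{aligned}
\theta_j&\mapsto2d,&\qquad\pair{u,x_j}\pair{x_j,v}&\mapsto-d\,\pair{u,v},\\
\eta_j&\mapsto ne,& [u,y_j][y_j,v]&\mapsto-e\,[u,v].
\end{aligned}
\end{equation}
Here $u,v$ come from the other factors. All other products of two brackets of degree one in the $j$-th factor are sent to zero. This applies in particular to products that involve both $x_j$ and $y_j$. To deduce these rules from \eqref{matsusaka}, multiply $u$ and $v$ by complex scalars and compare coefficients. We write $\int_j$ for the operation of taking the part of degree two in the $j$-th factor and applying \eqref{rules}.

Next consider a factor on which a monomial has degree three. Give $x_j$ weight $1$ in the left slot of a bracket and $-1$ in the right slot, and give $y_j$ the weights $2$ and $-2$. Since $Z$ is an average, the monomial contributes zero unless its total weight is divisible by $8$. The weight is at most $6$ in absolute value, so the only surviving pattern is $\pm(1+1-2)$.

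An arithmetic intersection number on $Z^m$ has total degree $2m+2$. By Lemma~\ref{lem:contract}(a) only the multidegrees $(4,2,\dots,2)$ and $(3,3,2,\dots,2)$ and their permutations contribute. In the second case the rules leave us with multiples of
\begin{equation}\label{theta-term}
p_{12}^2\,[y_2,y_1]\cdot Z^2=p_{21}^2\,[y_1,y_2]\cdot Z^2=-h(Z).
\end{equation}

For $a\in\rr$ and $t\in\cc$ put $T(a,t)=a(\theta_1+\theta_2)+t\,p_{12}+\bar t\,p_{21}$. With $T_j=T(a_j,t_j)$, the rules give
\begin{equation}\label{two-three}
\begin{split}
\int_2T_1T_2&=d\,\bigl(4a_1a_2-2\Re(t_1\bar t_2)\bigr)\,\theta_1,\\
\int_2T_1T_2T_3&=d\,\Bigl(6a_1a_2a_3-2\sum_{\mathrm{cyclic}}a_1\Re(t_2\bar t_3)\Bigr)\,\theta_1^2 .
\end{split}
\end{equation}

\subsection{Cutting down a power}\label{sec:cut}
Let $Z$ be balanced and $m\in\{2,3\}$. Let $x''$ and $y''$ be complex linear combinations of the $x_j$ and of the $y_j$. Let $L\in\NS(J^m)_\rr$ be a nef linear combination of the classes $p_{jk}$ and $[y_j,y_k]$. We think of $L^{m-1}\cdot Z^m$, with the maps $x''$ and $y''$, as a formal configuration.

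Applying \eqref{rules} in cohomology to all $m$ factors shows that it satisfies the same rules again, with new constants $d''$ and $e''$. In other words its degree operator is $d''1_A\oplus e''1_B$.

Now let $u,v$ come from further factors. The expression $L^{m-1}\pair{x'',u}^2[v,y'']$ has degree $2m+1$ on $Z^m$. In each contributing monomial one factor has degree three and the others have degree two. The rules therefore reduce it to
\begin{equation}\label{multiplier}
s\,\pair{x,u}^2[v,y]
\end{equation}
on a single copy of $Z$. We call the constant $s$ the \emph{multiplier}.

\begin{lem}\label{lem:cut}
Assume that $d'',e''>0$. There are balanced configurations $Y_j$ whose parameters tend to $(d'',e'')$, such that $h(Y_j)\to|s|^2h(Z)$ and
\[
\begin{split}
\limsup b(Y_j)&\le\theta(x'')^2L^{m-1}\cdot Z^m,\\
\limsup c(Y_j)&\le\theta(x'')\eta(y'')L^{m-1}\cdot Z^m .
\end{split}
\]
Suppose that $m=2$, and that $Z^2$ is a sum of positive multiples $S$ of integral surfaces with $\deg(L^2\cdot S)>0$. Then from the bound for $b$ we may subtract
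\begin{equation}\label{gain}
\sum_S\frac{L^3\cdot S}{3\deg(L^2\cdot S)}\,\deg(\theta(x'')^2\cdot S).
\end{equation}
\end{lem}

\begin{proof}
Choose ample rational classes $L_j\to L$ on $J^m$. Apply Lemma~\ref{lem:small} with $L_j$ and $\kappa=-1/j$ to each component of $Z^m$, and if $m=3$ apply it again to each component of the result. In the last situation of the lemma we take instead
\[
\kappa=\frac{L_j^3\cdot S}{3\deg(L_j^2\cdot S)}-\frac1j
\]
on $S$. We obtain effective one-cycles $Y_j$ of class $L_j^{m-1}\cdot Z^m$. With the maps $x''$ and $y''$ they satisfy the bounds for $b$ and $c$, and $D(Y_j)\to d''1_A\oplus e''1_B$.

By Lemma~\ref{lem:cubic} we may replace both copies of $Y_j$ in the definition of $h(Y_j)$ by $L_j^{m-1}\cdot Z^m$. Passing to the limit and using \eqref{multiplier} on both sides gives $h(Y_j)\to|s|^2h(Z)$. Finally we apply Lemma~\ref{lem:balance}(b).
\end{proof}

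\section{The triple product}\label{sec:triple}

Our first construction bounds $\gamma$ in terms of $\beta$, at an arbitrarily small cost in $\beta$.

\begin{prop}\label{prop:triple}
Let $Z$ be a negative configuration and let $\delta>0$. There is a negative configuration $Z'$ with
\[
\beta(Z')\le\beta(Z)+\delta,\qquad\gamma(Z')\le\tfrac34\,\gamma(Z)+\tfrac n2\,\beta(Z).
\]
\end{prop}

\begin{proof}
We normalize $Z$, and write $b,c,h$ for its invariants. Let $\omega=\exp(2\pi i/3)$. On $Z^3$ we take
\[
L=\theta(\omega x_1+\omega^2x_2+x_3),\qquad x''=x_1+x_2+x_3,\qquad y''=y_1+y_2+y_3 .
\]
These data are invariant under cyclic permutation of the factors. Put $w=\omega x_1+\omega^2x_2$ and $w'=x_1+x_2$. Then
\[
\theta(w)=T(1,\omega^2),\qquad\theta(w')=T(1,1),\qquad\theta(w,w')=T(-1,2\omega).
\]
For maps $w_j$ that do not involve the third factor, \eqref{rules} gives
\[
\int_3\prod_j\theta(w_j+x_3)=2\sum_j\prod_{l\ne j}\theta(w_l)-\sum_{j<k}\theta(w_j,w_k)\prod_{l\ne j,k}\theta(w_l).
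\]
Hence
\begin{equation}\label{int3}
\begin{split}
\int_3L^2&=2\,T(1,\omega^2),\\
\int_3L^2\theta(x'')&=2\,T(1,\omega^2)\,T(3,-3\omega),\\
\int_3L^2\theta(x'')^2&=2\,T(1,\omega^2)\,T(1,1)\,T(4,-5\omega).
\end{split}
\end{equation}
By \eqref{rules} and \eqref{two-three}, the operation $\int_2$ sends these three expressions to
\begin{equation}\label{int23}
4,\qquad18\,\theta_1,\qquad36\,\theta_1^2 .
\end{equation}
The first value gives $e''=3\cdot4=12$. The second gives $2d''=18\cdot2$, so $d''=18$. The third gives
\[
\theta(x'')^2L^2\cdot Z^3=108\,b,
\]
since monomials of multidegree $(3,3,2)$ that do not involve the $y_j$ contribute zero.

We now compute $\theta(x'')\eta(y'')L^2\cdot Z^3$ by expanding $\eta(y'')$. Consider the term $\eta_3$. The monomials of degree four in the third factor contribute $18c$, by \eqref{int23} and cyclic symmetry. Those of degree three contribute zero. Those of degree two contribute
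\[
n\;T(1,\omega^2)^2\,T(1,1)\cdot Z^2=12nb .
\]
Next consider the term $[y_1,y_2]+[y_2,y_1]$. Only the multidegree $(3,3,2)$ contributes. In the second line of \eqref{int3} both $p_{12}^2$ and $p_{21}^2$ have coefficient $-6$, so by \eqref{theta-term} the contribution is $12h$. Summing cyclically, we find
\[
\theta(x'')\eta(y'')L^2\cdot Z^3=54c+36nb+36h .
\]

It remains to find the multiplier. Put $q_j=\pair{x_j,u}$. The rules give
\[
\begin{split}
\int_3L^2\pair{x'',u}^2&=2\,\theta(w)\pair{w',u}\pair{w'-2w,u}\\
&=2\,T(1,\omega^2)\,(q_1+q_2)\bigl((1-2\omega)q_1+(1-2\omega^2)q_2\bigr).
\end{split}
\]
Applying $\int_2$ we obtain $2\bigl(2(1-2\omega)-4\omega^2\bigr)q_1^2=12\,q_1^2$. Thus each of the three terms $[v,y_j]$ contributes $12$, and $s=36$.

For the configurations $Y_j$ of Lemma~\ref{lem:cut} we conclude, using $h=-1$, that
\[
\begin{split}
\limsup\beta(Y_j)&\le\frac{12\cdot108\,b}{36^2}=b,\\
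\limsup\gamma(Y_j)&\le\frac{18\,(54c+36nb-36)}{36^2}=\tfrac34c+\tfrac n2b-\tfrac12 .
\end{split}
\]
We take $Z'=Y_j$ with $j$ large.
\end{proof}

\section{The double product}\label{sec:double}

\subsection{Adjusting the components}
The term \eqref{gain} is not linear in the cycle. In order to estimate it we need to control the degree operator of each component of $Z$ separately.

\begin{lem}\label{lem:adjust}
Let $Z$ be balanced with parameters $(1,1)$, and let $\delta>0$. There is a balanced configuration $Z'$ with parameters $(n+3,1)$ such that
\[
b(Z')\le b(Z)+\delta,\qquad c(Z')\le c(Z)+\delta,\qquad|h(Z')-h(Z)|\le\delta,
\]
and such that $Z'$ is a sum of positive multiples $Z_k$ of integral curves satisfying
\begin{equation}\label{regular}
D_A(Z_k)=r_k1_A,\qquad\deg(\eta(y)\cdot Z_k)\le r_k,\qquad r_k>0 .
\end{equation}
\end{lem}

\begin{proof}
We first make $D_A$ invertible on $V$ for every component. Let $C\subset J$ be a component of $Z$, and let $H$ be ample on $J$. By Bertini's theorem there is an integral curve $C'\subset C\times A$ cut out by divisors whose classes are multiples of $H+\theta_A$. Replace $C$ by $C'/\deg(C'/C)$, and $x$ by $x+t\,1_A\mathrm{pr}_A$ with $t$ real. This does not change $D_B$, and it adds a positive multiple of $t^21_A$ to $D_A$. All our invariants are polynomials in $t$, and they take their old values at $t=0$. Fix $t\ne0$ so small that $b$, $c$ and $h$ change by at most $\delta$, and that the total degree of $\theta(x)+\eta(y)$, which was $2+n$, stays below $n+3$.

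Write $Z_k$ for the resulting weighted components. Choose
\[
r_k\ge\deg\bigl((\theta(x)+\eta(y))\cdot Z_k\bigr)\qquad\text{with}\qquad\sum_kr_k=n+3 .
\]
Fix $k$. By \eqref{commutes} the operator $D_A(Z_k)$ acts on $V$, with eigenvalues $d_1,d_2>0$. By \eqref{matsusaka} we have $d_1+d_2\le r_k$. Put $t_1=(d_2/r_k)^{1/2}$ and $t_2=(d_1/r_k)^{1/2}$, so that $t_1,t_2\le1$. If $d_1=d_2$, let $G=t_11_A$. Otherwise let $\pi_1,\pi_2$ be the spectral idempotents of $D_A(Z_k)$ for $d_1,d_2$, and let $G=t_1\pi_1+t_2\pi_2$.

We claim that inside arithmetic intersection numbers
\begin{equation}\label{det}
\theta(Gx)^2=(t_1t_2)^2\,\theta(x)^2,\qquad\pair{Gx,x'}^2=t_1t_2\,\pair{x,x'}^2 .
\end{equation}
This is clear if $d_1=d_2$. Otherwise each $\pi_j\iota$ is a unitary datum of rank one, and $\pair{\cdot,\cdot}$ is the sum of the two associated forms $\pair{\cdot,\cdot}_j$. Lemma~\ref{lem:null} applies to $\pair{x+\lambda x',x+\lambda x'}_j$ for every $\lambda\in\cc$. Comparing coefficients shows that $\pair{x,x}_j^2$ and $\pair{x,x'}_j^2$ contribute zero, and \eqref{det} follows.

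Now replace $(Z_k,x,y)$ by
\[
\bigl((t_1t_2)^{-2}Z_k,\ Gx,\ t_1t_2\,y\bigr).
\]
The operator $D_B(Z_k)$ is unchanged, and by \eqref{det} so are $b(Z_k)$ and $h(Z_k,\cdot)$. The number $c(Z_k)$ does not increase, because $\theta(x)-\theta(Gx)$ is nef. The new eigenvalues of $D_A(Z_k)$ are $d_1/t_2^2=r_k$ and $d_2/t_1^2=r_k$. We do this for every $k$, and let $Z'$ be the average of the sum.
\end{proof}

\subsection{Lowering the height}

\begin{prop}\label{prop:double}
Let $Z$ be a negative configuration, and write $\beta=\beta(Z)$, $\gamma=\gamma(Z)$ and $d=n+3$. For $0<\varepsilon\le1$ and $\delta>0$ there is a negative configuration $Z'$ with
\[
\beta(Z')\le\beta-\frac{\varepsilon}{2d}+\frac{5\varepsilon^2}{2d}\,(n\beta+2d\gamma+1)+\delta .
\]
\end{prop}

\begin{proof}
We normalize $Z$ and apply Lemma~\ref{lem:adjust}. Thus we may assume that $Z$ has parameters $(d,1)$ and satisfies \eqref{regular}, and that $b\le\beta$, $c\le\gamma$ and $h=-1$ up to errors that are as small as we please. On $Z^2$ we take
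\[
\begin{gathered}
L_0=\theta(x_1+ix_2)=T(1,-i),\qquad M=\eta(y_1-y_2),\qquad L=L_0+\varepsilon M,\\
x''=x_1+x_2,\qquad y''=\zeta y_1+\bar\zeta y_2 .
\end{gathered}
\]

\medskip
\noindent\emph{The parameters.}
We have $2d''\ge\deg(\theta(x'')L_0\cdot Z^2)=8d^2>0$. In $[u,y''][y'',v]\,L$ each of the two terms $[u,y_j][y_j,v]$ gives $-(2d+n\varepsilon)[u,v]$. The two cross terms cancel, since $\zeta^2+\bar\zeta^2=0$. Hence
\[
e''=4d+2n\varepsilon .
\]

\medskip
\noindent\emph{The multiplier.}
Put $q_j=\pair{x_j,u}$ again. We have $[v,y'']=\bar\zeta[v,y_1]+\zeta[v,y_2]$, and
\[
\begin{split}
\int_2L_0\,(q_1+q_2)^2[v,y'']&=2d(1+i)\bar\zeta\;q_1^2[v,y_1],\\
\int_2M\,(q_1+q_2)^2[v,y'']&=(n\bar\zeta+\zeta)\;q_1^2[v,y_1].
\end{split}
\]
The operation $\int_1$ gives the complex conjugate coefficients. Therefore
\begin{equation}\label{s-bound}
s=\sqrt2\,\bigl(4d+(n+1)\varepsilon\bigr),\qquad\text{and so}\qquad s^2\ge8d\,e'' .
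\end{equation}

\medskip
\noindent\emph{The height.}
From \eqref{two-three} we get $\theta(x'')^2L_0\cdot Z^2=8db$. Let $|t|=1$. Then
\[
\int_2\theta(x_1+tx_2)^2M=n\,\theta_1^2+2d\,\theta_1\eta_1 ,
\]
and symmetrically for $\int_1$. The monomials of multidegree $(3,3)$ that survive are $-\bar t^2p_{12}^2[y_2,y_1]$ and its conjugate. Thus
\[
\mu(t):=\theta(x_1+tx_2)^2M\cdot Z^2=2nb+4dc+2\Re(t^2)\,h .
\]
In particular
\begin{equation}\label{before}
\theta(x'')^2L\cdot Z^2=8db+\varepsilon\mu(1),\qquad L_0^2M\cdot Z^2=\mu(i).
\end{equation}

We now estimate \eqref{gain}. Let $S=Z_k\times Z_l$. By \eqref{regular} and \eqref{matsusaka},
\[
\deg(\theta(x'')^2\cdot S)=\deg(L_0^2\cdot S)=4r_kr_l .
\]
The classes $2(\theta_1+\theta_2)-L_0$ and $2(\eta_1+\eta_2)-M$ are nef. With \eqref{regular} this gives $\deg(L_0M\cdot S)\le16r_kr_l$ and $\deg(M^2\cdot S)\le8r_kr_l$. Hence
\[
0<\deg(L^2\cdot S)\le4r_kr_l\,(1+10\varepsilon).
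\]
Since $L_0$ and $M$ are nef we also have $L^3\cdot S\ge3\varepsilon\,L_0^2M\cdot S\ge0$. It follows that \eqref{gain} is at least $\varepsilon(1-10\varepsilon)\mu(i)$. We subtract this from the first number in \eqref{before} and use
\[
\mu(1)-\mu(i)=4h .
\]
The configurations $Y_j$ of Lemma~\ref{lem:cut} then satisfy
\[
\limsup b(Y_j)\le8db+4\varepsilon h+20\varepsilon^2(nb+2dc-h).
\]
By \eqref{s-bound} we have $\limsup\beta(Y_j)\le\limsup b(Y_j)/(8d\,|h|)$. The proposition follows.
\end{proof}

\section{Proof of the cubic inequality}\label{sec:proofC}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that the inequality fails for a real one-cycle $Z_+-Z_-$, where $Z_+$ and $Z_-$ are effective. The class $\pair{x,x'}^2[y',y]$ changes sign when we apply $[-1]$ to one factor. Hence the inequality also fails for the effective cycle $Z_++[-1]_*Z_-$. By Lemma~\ref{lem:balance}(a), negative configurations exist. Let $\beta_*\ge0$ be the infimum of $\beta$ over all of them, and put
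\[
\gamma_*=2n(\beta_*+1)+1,\qquad d=n+3,\qquad K=n(\beta_*+1)+2d\gamma_*+1 .
\]

Let $0<\delta<1$, and start from a negative configuration with $\beta<\beta_*+\delta$. We apply Proposition~\ref{prop:triple} repeatedly, each time keeping $\beta<\beta_*+\delta$. Each step replaces $\gamma$ by a number that is at most $\frac34\gamma+\frac n2(\beta_*+1)$. After finitely many steps we reach a negative configuration with
\[
\beta<\beta_*+\delta,\qquad\gamma\le\gamma_* .
\]
Proposition~\ref{prop:double} with $\varepsilon=1/(10K)$ now produces a negative configuration $Z'$ with
\[
\beta(Z')\le\beta_*+2\delta-\frac1{40\,dK}.
\]
The constant $K$ does not depend on $\delta$. For small $\delta$ this contradicts the definition of $\beta_*$.
\end{proof}

\section{Heights of cycles}\label{sec:appl}

\subsection{Heights and the Poincar\'e bundle}
Let $J$ be an abelian variety of dimension $N$ with a symmetric ample line bundle $\Theta$, and put $Q=\Theta(\mathrm{pr}_1,\mathrm{pr}_2)\in\NS(J\times J)$. By Lemma~\ref{lem:cubic} the number $Q^3\cdot(Z\times Z')$ depends only on the rational equivalence classes of the one-cycles $Z$ and $Z'$. We use two known formulas.

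First, let $N\ge3$, and let $z\in\CH^2(J)_\qq$ satisfy $[m]^*z=m^3z$ for all $m$ and $\Theta^{N-2}z=0$. Put $Z=\Theta^{N-3}z$. Then by \cite[Theorem~1.3 and~\S5]{gu}
\begin{equation}\label{gu}
6\,(N-3)!\;h^0(\Theta)\;\pair{z,\Theta^{N-3}z}_{\mathrm{BB}}=-Q^3\cdot(Z\times Z).
\end{equation}
Second, let $X$ be a curve of genus $g\ge2$. Embed it in its principally polarized Jacobian by means of a class $\xi$ such that $(2g-2)\xi$ is canonical. By \cite[Theorems~1.5.6 and~2.3.5]{zhgs}, see also \cite[Theorem~1.2]{gu}, the height of the Ceresa cycle of $X$ is a positive multiple of
\begin{equation}\label{zhang}
-Q^3\cdot(X\times X).
\end{equation}

\subsection{Actions of CM fields}\label{sec:CM}
Let $A$ and $E$ be as in Theorem~\ref{thm:A}. An embedding $\sigma$ identifies one factor of $E\otimes\rr$ with $\cc$. This gives a unitary datum on $A$ of rank two, with $V=V_\sigma$. Let $P_\sigma\in\NS(A\times A)_\cc$ be the class $\pair{x,x'}$ for this datum. Then $P_{\bar\sigma}$ is the class $\pair{x',x}$, and
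\[
\theta_A(\mathrm{pr}_1,\mathrm{pr}_2)=\sum_\sigma P_\sigma,\qquad(u\times\mathrm{id})^*P_\sigma=\sigma(u)P_\sigma\quad\text{for }u\in E.
\]

Each of these data satisfies the hypothesis of Theorem~\ref{thm:C}. Indeed, $\bigoplus_\sigma\bigwedge^2V_\sigma$ is the complexification of the rational Hodge structure $\bigwedge^2_EH^1(A,\qq)$. If a curve paired non-trivially with it, then by semisimplicity it would contain a non-zero Hodge class. As it is a line over $E$, it would then consist of Hodge classes, and $A$ would be of Weil type.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $Z=\Theta^{N-3}z$ and $Q_B=\theta_B(\mathrm{pr}_1,\mathrm{pr}_2)$. For $(u,\epsilon)\in U$ the projection formula gives
\[
Q^3\cdot\bigl((u,\epsilon)_*Z\times Z\bigr)=\Bigl(\sum_\sigma\sigma(u)P_\sigma+\epsilon\,Q_B\Bigr)^3\cdot(Z\times Z).
\]
Since $U$ preserves $\Theta$, the assumption on $z$ shows that the left hand side is a linear combination of the characters $\sigma(u)^2\epsilon$ of $U$. By Hilbert's Theorem~90 the elements $u$ are dense in the norm one subgroup of $E\otimes\rr$. Hence on the right hand side the character $\sigma(u)^2\epsilon$ belongs only to the monomial $P_\sigma^2Q_B$. By linear independence of characters we obtain
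\[
-Q^3\cdot(Z\times Z)=-3\sum_\sigma P_\sigma^2\,Q_B\cdot(Z\times Z).
\]
Give $B\times B$ the product polarization and the unitary datum $\iota(i)(y_1,y_2)=(-y_2,y_1)$, and embed $B$ as the first factor. The class $[y',y]$ restricts to $\frac12Q_B$. Theorem~\ref{thm:C} now shows that $-P_\sigma^2Q_B\cdot(Z\times Z)\ge0$ for every $\sigma$. We conclude by \eqref{gu}.
\end{proof}

\subsection{The Ceresa cycle}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $X$ be the curve $y^5=x(x-1)(x-t)$, and let $\phi$ be the automorphism that multiplies $y$ by a primitive fifth root of unity. It generates an action of $E=\qq(\mu_5)$ on $J=\Jac X$, with $\dim_EH^1(J,\qq)=2$. The forms $dx/y^4$ and $x\,dx/y^4$ are holomorphic and span one of the eigenspaces, so $J$ is not of Weil type. The first form has divisor $6\cdot\infty$. We may therefore take $\xi=\infty$, and then $X\subset J$ is stable under $\phi$.

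With the notation of \S\ref{sec:CM}, the number \eqref{zhang} is the sum of the terms
\begin{equation}\label{terms}
-P_\sigma P_\tau P_\rho\cdot(X\times X).
\end{equation}
Applying $\phi\times\mathrm{id}$ shows that such a term vanishes unless $\sigma(\phi)\tau(\phi)\rho(\phi)=1$. Three distinct non-zero residues modulo $5$ never sum to zero, so we may assume that $\tau=\sigma$. Then \eqref{terms} is non-negative by Theorem~\ref{thm:C}, applied with $A=B=J$, with the data given by $\sigma$ and $\bar\rho$, and with the diagonal image of $X$ as the cycle.

Now let $X$ be a curve whose Jacobian $J$ is of CM type. Then $(\End(J)_\rr,\dagger)$ is a product of complex matrix algebras with their standard involutions. The diagonal entries and their complex conjugates give $2g$ unitary data $\iota_\sigma$ of rank one, and again $Q=\sum_\sigma P_\sigma$. Each line $V_\sigma$ has type $(1,0)$ or $(0,1)$, so in \eqref{terms} we may assume that $V_\sigma$ and $V_\tau$ have the same type. By Lemma~\ref{lem:null}, used as in the proof of \eqref{det}, the squares $P_\sigma^2$ and $P_\tau^2$ contribute zero. If $\sigma=\tau$ the term therefore vanishes. Otherwise $\iota_\sigma+\iota_\tau$ is a unitary datum of rank two whose line $\bigwedge^2V$ has type $(2,0)$ or $(0,2)$. For this datum $\pair{x,x'}^2$ contributes $2P_\sigma P_\tau$, and Theorem~\ref{thm:C} again shows that \eqref{terms} is non-negative.

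In both cases the inequality $h(\mathcal X/S)\ge\lambda(\mathcal X/S)$ follows from \eqref{fundamental}.
\end{proof}

\end{document}
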